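# Bressan's mixing bound up to a power, and uniqueness of flows with bounded deformation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bressan conjectured that an incompressible flow of cost $M=\int\|Du\|_{L^1}\,dt$ cannot mix below the scale $e^{-CM}$. This was recently disproved, and the only known general lower bound on the mixing scale was the reciprocal of a tower of exponentials. We prove the lower bound $\exp(-CM^4\log^4M)$, for $M\ge2$, in every dimension. It follows from a stability estimate for flows of BV fields with a power-of-logarithm modulus. We then extend the DiPerna–Lions–Ambrosio theory to all divergence-free fields of bounded deformation, for which only the symmetric part of the gradient is a measure.

## 1. Introduction

Let $d\ge2$ and $u\in L^1((0,T)\times\mathbb T^d;\mathbb R^d)$. Write $Eu=\frac12(Du+Du^{\mathsf T})$ and
$$M_{BV}=\int_0^T|Du_t|(\mathbb T^d)\,dt,\qquad M_{BD}=\int_0^T|Eu_t|(\mathbb T^d)\,dt .$$
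A *regular Lagrangian flow* is a family of trajectories $\Phi_t(x)$ of $u$, with $\Phi_0(x)=x$, that pushes Lebesgue measure forward to measures of uniformly bounded density.

Kumar [20] showed that a continuous divergence-free field in $W^{1,p}$, $p<d$, can have several trajectories from almost every point. The uniqueness theory of DiPerna–Lions [16] and Ambrosio [2] is therefore a theory of families of trajectories that do not concentrate. How much concentration can be allowed is now known, apart from one endpoint [9, 10, 12, 18]. We address two basic questions that remain at $p=1$.

**How fast can trajectories separate?** Let $A=\{0\le x_d<1/2\}$ and $0<\kappa<1/2$. The flow *mixes $A$ to scale $\varepsilon$* if $\Phi_T(A)$ occupies a fraction between $\kappa$ and $1-\kappa$ of every ball of radius $\varepsilon$. Bressan [8] conjectured that this forces $\log(1/\varepsilon)\le C_\kappa(1+M_{BV})$. The known results are as follows.

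- Crippa and De Lellis [14] proved this with $\|Du\|_{L^p}$, $p>1$, in place of $\|Du\|_{L^1}$. It also holds for special classes of BV flows [13, 17].
- Bou-Rabee and Cooperman [7] disproved the conjecture. Their divergence-free fields have $\log(1/\varepsilon)\ge cM_{BV}\log M_{BV}$.
- For general divergence-free BV fields, Huysmans and Said [19] bound $1/\varepsilon$ by a tower of exponentials whose height is exponential in $M_{BV}$. They present the autonomous case and refer to Huysmans's thesis for time-dependent fields.

**Is the full gradient needed?** Korn's inequality fails in $L^1$ [21], so $M_{BD}<\infty$ is strictly weaker than $M_{BV}<\infty$. Uniqueness is known when $Eu\in L^1$ (Capuzzo Dolcetta and Perthame [11]) and when $Eu$ has no Cantor part (Ambrosio, Crippa and Maniglia [4]). To our knowledge the general case has remained open since [4].

### Results

**Theorem A (mixing).** *Let $\operatorname{div}u=0$ and $M=M_{BV}<\infty$. If the flow mixes $A$ to scale $\varepsilon$, then*
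$$\log(1/\varepsilon)\le C_{\kappa,d}\,(1+M)^4\log^4(2+M).$$
*Moreover, let $\rho_0\not\equiv0$ have mean zero and $|\rho_0|\le1$, and let $\rho_T$ be its transport by the flow. Then*
$$\|\rho_T\|_{\dot W^{-1,1}}\ge\exp(-C_dB^4\log^4B),\qquad B=2+\frac{1+M}{\|\rho_0\|_{\dot W^{-1,1}}}.$$

Here $\|\rho\|_{\dot W^{-1,1}}=\sup\{\int\rho\psi:|\nabla\psi|\le1\}$. The same lower bound follows for the larger $\dot H^{-1}$ norm.

**Theorem B (bounded deformation).** *Let $\operatorname{div}u=0$ and $M_{BD}<\infty$. Then $u$ has a unique regular Lagrangian flow $\Phi$. Each $\Phi_t$ preserves measure and is invertible almost everywhere. For $\rho_0\in L^\infty$, the only bounded weak solution of $\partial_t\rho+\operatorname{div}(\rho u)=0$ with datum $\rho_0$ is $\rho_0\circ\Phi_t^{-1}$. In particular, bounded solutions are renormalized.*

Both theorems follow from one stability estimate. We write $\mathbb E$ for integration against a finite measure $\mathbb P$, which need not be a probability measure.

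**Theorem C (stability).** *Let $\operatorname{div}u=0$. Let $X,Y:[0,T]\to\mathbb T^d$ be absolutely continuous curves depending measurably on $\omega\in(\Omega,\mathbb P)$. Suppose that for every $t$ the images of $\mathbb P$ under $X_t$ and $Y_t$ are at most Lebesgue measure. Put*
$$\eta=\mathbb E|X_0-Y_0|+\mathbb E\int_0^T\big(|\dot X_t-u(t,X_t)|+|\dot Y_t-u(t,Y_t)|\big)\,dt .$$
*For $N\ge2$, the estimate*
$$\mathbb E\sup_t|X_t-Y_t|\le C_d(1+M)\,N^{-1/4}\log N$$
*holds in each of the following cases:*

*(a) $M=M_{BV}$ and $\eta\le e^{-N}$;*

*(b) $M=M_{BD}$ and $\eta\le\exp(-e^{3N})$.*

For example, if $X$ and $Y$ are measure-preserving flows of $u$ and of another integrable field $v$, then $\eta=\|u-v\|_{L^1}$. Kumar's example shows that the density bound is needed for both families.

We do not claim that the exponent $4$ is optimal. By [7] and Theorem A, the largest possible $\log(1/\varepsilon)$ in the plane lies between $cM\log M$ and $CM^4\log^4M$. Bressan also allowed nearly incompressible flows, which we do not treat.

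### Method

As in [14], we differentiate $\mathbb E\log|X-Y|$. The result has the form $\int W:Du$, where $W$ is a sum of $N$ bounded fields, one for each scale. The trivial bound is $|W|\le CN$.

We group the scales into $\sqrt N$ blocks. In each block we may measure $X-Y$ in an anisotropic norm, an idea from [2, 6], and we may add fields that integrate to zero against $Du$. We use this freedom to make each block almost tangent to a level set of a convex potential, evaluated at the sum of the coarser blocks. The total is then much smaller than $N$. This steering is modelled on Blackwell's approachability argument [5], and the potential is the matrix exponential used in [1].

The norms now vary in space and time. Their variation along the flow can be controlled because they are built from particle positions rather than from $Du$.

For bounded deformation we find one range of scales on which Korn's inequality does hold. We then apply the BV estimate in rotating frames.

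**Notation.** Constants $C,c>0$ depend only on $d$. Matrices carry the Frobenius norm and inner product $W:W'$, and $(Du)_{ik}=\partial_ku_i$. We fix a radial mollifier $\phi\ge0$, supported in $B_1$ and positive on $\overline B_{1/2}$, and set $\phi_s=s^{-d}\phi(\cdot/s)$.

## 2. The main estimate

**Proposition 1.** *Let $M=M_{BV}<\infty$, and let $(\Omega,\mathbb P)$ be a finite measure space. Suppose each $\omega$ carries, measurably, an interval $[t_0,t_1]\subset[0,T]$ and absolutely continuous curves $X,Y:[t_0,t_1]\to\mathbb T^d$. Assume:*

*(i) $\mathbb P(t_0<t<t_1,\ X_t\in B)\le|B|$ for all $t$ and all Borel sets $B$, and likewise for $Y$;*

*(ii) $\operatorname{div}u=0$ on $(0,T)\times U$, where the open set $U$ contains all the balls $B(X_t,1/10)$.*

*Put $\nu_t=|\dot X_t-u(t,X_t)|+|\dot Y_t-u(t,Y_t)|$. For $N\ge2$ let $\Lambda(s)=\log^+(e^Ns)$. Then*
$$\mathbb E\,\big|\Lambda(|X_{t_1}-Y_{t_1}|)-\Lambda(|X_{t_0}-Y_{t_0}|)\big|\le CN^{3/4}\log N\Big(M+\mathbb P(\Omega)+e^N\,\mathbb E\int_{t_0}^{t_1}\nu_t\,dt\Big).$$

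*Proof of Theorem C(a).* The density bound gives $\mathbb P(\Omega)\le1$. Take $t_0=0$, and let $t_1$ be the first time at which $|X-Y|$ is maximal. We have $\mathbb E\Lambda(|X_0-Y_0|)\le e^N\eta\le1$. Also $s\le C(1+\Lambda(s))/N$ for $0\le s\le\sqrt d$, as one sees by treating $s\le e^{-N/2}$ and $s>e^{-N/2}$ separately. Now apply Proposition 1. ∎

Sections 3 and 4 prove Proposition 1. It is trivial for bounded $N$, so we assume that $N$ is large in terms of $d$. We set
$$\delta=N^{-1/4},\qquad L=N^{1/2}=\delta^{-2}.$$

## 3. A matrix potential and adapted kernels

For $d\times d$ matrices $W$ and $\Sigma$, define symmetric $2d\times2d$ matrices
$$\widehat W=\begin{pmatrix}0&W\\W^{\mathsf T}&0\end{pmatrix},\qquad R(\Sigma)=\delta\exp(\widehat\Sigma/2).$$
If $s_1\ge\dots\ge s_d$ are the singular values of $\Sigma$, then $|R(\Sigma)|^2=2\delta^2\sum_i\cosh s_i$. This is our potential. Let
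$$\mathcal S=\{R(\Sigma):\tfrac14\le|R(\Sigma)|^2\le1\}.$$
Then
$$R(\Sigma)\in\mathcal S\quad\Longrightarrow\quad|\Sigma|\le C\log(1/\delta).\tag{3.1}$$

For symmetric $R$, define a norm and a linear form by
$$\|W\|_R=|\widehat WR|+\delta|\widehat W|,\qquad \ell_R(W)=\operatorname{tr}(R\widehat WR).$$
For $R\in\mathcal S$ we have $\delta|W|\le\|W\|_R\le C|W|$. Directly from the definitions,
$$\begin{aligned}\|W\|_{R'}&\le(1+|R-R'|/\delta)\,\|W\|_R,\\ |\ell_{R'}(W)-\ell_R(W)|&\le|R-R'|\,(\|W\|_R+\|W\|_{R'}).\end{aligned}\tag{3.2}$$

**Lemma 2.** *Let $R^s=R(\Sigma+sW)$ and $R=R^0$. Then*
$$|\partial_sR^s|\le\|W\|_{R^s},\qquad\partial_s|R^s|^2=\ell_{R^s}(W).\tag{3.3}$$
*If $\|W\|_R\le\delta/2$, then*
$$|R^1-R|\le2\|W\|_R,\qquad\big||R^1|^2-|R|^2\big|\le|\ell_R(W)|+3\delta\|W\|_R .$$

*Proof.* Work in an orthonormal eigenbasis of $R^s$, with eigenvalues $p_a>0$. By Duhamel's formula,
$$(\partial_sR^s)_{ab}=\tfrac12\widehat W_{ab}\int_0^1p_a^\tau p_b^{1-\tau}\,d\tau .$$
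The square of the integral is at most $(p_a^2+p_b^2)/2$. Hence $|\partial_sR^s|\le\frac12|\widehat WR^s|$. The diagonal entries give the second formula in (3.3).

As long as $|R^s-R|\le\delta$, (3.2) gives $|\partial_sR^s|\le2\|W\|_R\le\delta$. So this condition persists on $[0,1]$. Both conclusions follow by integrating (3.3) and using (3.2). ∎

The next lemma represents the stretching of a pair by a kernel on which $\ell_R$ almost vanishes.

**Lemma 3.** *For each $R\in\mathcal S$ there are $\gamma\in[\delta,1]$, a Euclidean norm $|\cdot|_*$, and matrix kernels $K(x,z)$ and $K'(x,z)$, defined for $z\neq0$, with the following properties.*

*(a) $|x|\le|x|_*\le|x|/\gamma$, and the unit ball of $|\cdot|_*$ has volume $\gamma|B_1|$.*

*(b) If $u$ is smooth on $\mathbb R^d$ and divergence-free on $B(0,2|z|_*)$, then*
$$\nabla(\log|z|_*)\cdot(u(z)-u(0))=\int\big[(K+K')(x,z)+(K+K')(x-z,-z)\big]:Du(x)\,dx .$$

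*(c) $K$ is smooth. With*
$$q(x,z)=\gamma^{-1}|x|_*^{-d}\min\Big(1,\frac{|x|_*}{|z|_*}\Big)\mathbf 1\Big\{\frac{\delta^2}4\le\frac{|x|_*}{|z|_*}\le e^{\gamma/\delta}\Big\},$$
*we have, for all vectors $v,v'$,*
$$\|K\|_R+\delta^{-1}|\ell_R(K)|\le Cq,\qquad\|(v\cdot\nabla_x+v'\cdot\nabla_z)K\|_R\le\frac{Cq}{\gamma}\Big(\frac{|v|}{|x|_*}+\frac{|v'|}{|z|_*}\Big).$$
*Also $\int q(x,z)\,dx\le C\gamma/\delta$.*

*(d) $|K'(x,z)|\le C\delta^{-1}\gamma^{-1}|x|_*^{1-d}|z|_*^{-1}\mathbf 1\{|x|_*\le\delta^2|z|_*\}$.*

*Proof.* **The norm.** Write $R=R(\Sigma)$, with singular value decomposition $\Sigma=\sum s_i\,a_i\otimes n_i$. The eigenvectors of $\widehat\Sigma$ are $(a_i,\pm n_i)$, with eigenvalues $\pm s_i$. Therefore
$$\ell_R(W)=\sigma:W,\qquad\text{where }\sigma=\sum_i\sigma_i\,a_i\otimes n_i,\quad\sigma_i=2\delta^2\sinh s_i,$$
and
$$|\widehat WR|^2=\delta^2\sum_i\cosh s_i\,\big(|W^{\mathsf T}a_i|^2+|Wn_i|^2\big).$$
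Since $R\in\mathcal S$ and $\delta$ is small, $\sum\sigma_i\le1$ and $\sigma_1\ge c$. Set
$$\gamma=\max\{\delta,\ |\operatorname{tr}\sigma|,\ \sqrt{\sigma_2}\}.$$
Then $|a_1\cdot n_1|\le C\gamma$, and $\delta^2\cosh s_i\le2\gamma^2$ for $i\ge2$. Consequently
$$\|W\|_R\le C\big(|W^{\mathsf T}a_1|+|Wn_1|+\gamma|W|\big).\tag{3.4}$$

Let $G$ multiply $n_1$ by $\gamma$ and fix $n_1^\perp$. Define $|x|_*=|G^{-1}x|$, so that (a) holds. We have $|G^{-1}a_1|\le C$ and $|Gn_1|=\gamma$. Together with (3.4) and $\sigma_2\le\gamma^2$, this gives
$$\|G^{-1}\zeta\otimes Gy\|_R\le C|\zeta||y|,\qquad|\ell_R(G^{-1}\zeta\otimes Gy)|\le C\gamma|\zeta||y| .\tag{3.5}$$

**A first kernel.** Use coordinates $x=Gy$ and $z=G\zeta$. Let $\psi_\zeta(y)=\phi_{|\zeta|/4}(y-\zeta/2)$ and $\bar u=\int u(Gy)\psi_\zeta(y)\,dy$. Integration along rays gives
$$\bar u-u(0)=\int Du(Gy)\,Gy\,\Big(\int_1^\infty\tau^{d-1}\psi_\zeta(\tau y)\,d\tau\Big)dy .$$
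Split the inner integral as $m+m'$, corresponding to $\tau\le\delta^{-2}$ and $\tau>\delta^{-2}$. Put
$$k_0=m\,|\zeta|^{-2}\,G^{-1}\zeta\otimes Gy,\qquad k'=m'\,|\zeta|^{-2}\,G^{-1}\zeta\otimes Gy .$$
Since $\nabla\log|z|_*=G^{-1}\zeta/|\zeta|^2$,
$$\nabla(\log|z|_*)\cdot(\bar u-u(0))=\int(k_0+k')(y,\zeta):Du(Gy)\,dy .\tag{3.6}$$

Say that $f(y,\zeta)$ *has size $h$* if $|y|^i|\zeta|^l|\nabla_y^i\nabla_\zeta^lf|\le C_{i,l}\,h$ for all $i,l\ge0$. For matrix-valued $f$ we use the norm $\|\cdot\|_R$.

The integrand defining $m$ vanishes unless $|\zeta|/4\le\tau|y|\le3|\zeta|/4$. Thus $m$ has size $|y|^{-d}$ and is supported in $\delta^2/4\le|y|/|\zeta|\le1$. Likewise $|m'|\le C|y|^{-d}\mathbf 1\{|y|\le\delta^2|\zeta|\}$. Write $\tilde q(y,\zeta)=\gamma\,q(Gy,G\zeta)$. By (3.5), both $k_0$ and $f=\gamma^{-1}\ell_R(k_0)$ have size $\tilde q$.

**The correction.** We find $S$ of size $\tilde q$ such that
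$$\int S:Du(Gy)\,dy=0,\qquad|\ell_R(k_0-S)|\le C\delta\tilde q .$$

*Case $\gamma=\delta$.* Take $S=0$.

*Case $\gamma=|\operatorname{tr}\sigma|$.* Take $S=\gamma fI/\operatorname{tr}\sigma$. Then $\ell_R(k_0-S)=0$, and $S:Du=0$ by incompressibility.

*Case $\gamma^2=\sigma_2$.* Let $\chi$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Define
$$v(y,\zeta)=\chi\Big(\frac\delta\gamma\log\frac{|y|}{|\zeta|}\Big)\,y\int_0^1f(\tau y,\zeta)\,\tau^{d-1}d\tau .$$
This field has size $|y|\tilde q$. Without the cutoff its divergence in $y$ would be $f$. The cutoff equals $1$ on the support of $f$, and its gradient is at most $C\delta/(\gamma|y|)$. Hence
$$|\operatorname{div}_yv-f|\le C(\delta/\gamma)\tilde q .$$
In the basis $(n_i)$, define the compactly supported divergence-free fields
$$w^1=\sigma_1^{-1}\Big(\sum_{i\ge2}\partial_iv_i,\,-\partial_1v_2,\dots,-\partial_1v_d\Big),\qquad w^2=\gamma^{-1}(-\partial_2v_1,\,\partial_1v_1,\,0,\dots,0).$$
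Take $S=a_1\otimes Gw^1+a_2\otimes Gw^2$. Then
$$\int S:Du(Gy)\,dy=\sum_{i=1,2}\int w^i\cdot\nabla_y\big(a_i\cdot u(Gy)\big)\,dy=0,$$
and $\ell_R(S)=\sigma_1\gamma w^1_1+\gamma^2w^2_2=\gamma\operatorname{div}_yv$. By (3.4), $S$ has size $\tilde q$. The factor $\gamma^{-1}$ in $w^2$ is harmless because $a_2\perp a_1$ and $|Gn_1|=\gamma$.

Finally, set $K(x,z)=\gamma^{-1}(k_0-S)(y,\zeta)$ and $K'(x,z)=\gamma^{-1}k'(y,\zeta)$. The bounds above give (c) and (d). For (b), add (3.6) to the same formula with base point $z$ and separation $-z$. The average $\bar u$ is the same in both, and it cancels. ∎

## 4. Proof of Proposition 1

### 4.1. Preparations

We may assume that $\mathbb E\int\nu\,dt<\infty$. We may also assume that $u\in L^1_tC^k_x$ for every $k$. Indeed, mollifying in space does not increase $M$, and it preserves (ii) with radius $1/20$. By (i), it changes $\mathbb E\int\nu\,dt$ by an arbitrarily small amount.

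For a large integer $n$, let $\lambda_t=\min\{1,\,n\operatorname{dist}(t,\mathbb R\setminus(t_0,t_1))\}$. Then $\int|\dot\lambda|\,dt\le2$. By (i), the images of $\lambda_t\mathbb P$ under $X_t$ and $Y_t$ are at most Lebesgue measure. Put
$$\mathcal D(t)=\|Du_t\|_{L^1}+\mathbb E|\dot\lambda_t|+e^N\mathbb E[\lambda_t\nu_t].$$
Let $Z$ be a shortest vector from $X$ to $Y$. We shall prove
$$\Big|\mathbb E\int\dot\lambda\,\Lambda(|Z|)\,dt\Big|\le C\delta^{-3}\log(1/\delta)\int_0^T\mathcal D\,dt .\tag{4.1}$$
Letting $n\to\infty$ gives the proposition with the absolute value outside $\mathbb E$. To move it inside, apply that result separately to the two parts of $\Omega$ on which the increment of $\Lambda$ is positive and negative.

**Blocks of scales.** Let $r_j=e^{-jL}$. Fix a smooth $b\ge0$, supported in $[-1,1]$, with $\sum_{j\in\mathbb Z}b(\cdot+j)=1$. For integers $3\le j\le L-2$, put
$$b_j(s)=b(j+L^{-1}\log s),\qquad F_j(s)=\int_0^sb_j(\tau)\frac{d\tau}\tau .$$
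The function $b_j$ is supported in $[r_{j+1},r_{j-1}]$, and $r_{j+2}\ge e^{-N}$. Moreover
$$\Big|\sum_jF_j(s)-\Lambda(s)\Big|\le CL\qquad(0\le s\le\sqrt d).\tag{4.2}$$
Split these integers into six residue classes modulo $6$. Until the last step we fix one class, and the indices $i,j,k$ range over it. The indicators $\mathbf 1_j=\mathbf 1\{r_{j+2}\le|Z|\le r_{j-1}\}$ then satisfy
$$\sum_j\mathbf 1_j\le1 .\tag{4.3}$$

**A partition of unity.** Choose a maximal $\delta$-separated set $\{R_\alpha\}\subset\mathcal S$. Choose smooth functions $\chi_\alpha\ge0$, supported in $B(R_\alpha,2\delta)$, with $\sum\chi_\alpha=1$ on $\mathcal S$ and $|\nabla\chi_\alpha|\le C/\delta$. Any ball of radius $3\delta$ contains at most $C$ of the $R_\alpha$.

Lemma 3, applied to $R_\alpha$, provides $\gamma_\alpha$, $|\cdot|_\alpha$, $K_\alpha$, $K'_\alpha$ and $q_\alpha$.

### 4.2. Construction of the test fields

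We construct matrix fields $\Sigma_j(t,x)$, from coarse to fine scales, such that
$$R_j:=R(\Sigma_j)\in\mathcal S,\qquad|\nabla\Sigma_j|\le1/r_{j-3}.\tag{4.4}$$
The first one is a constant multiple of the identity with $|R_j|^2=1/2$. Given $\Sigma_j$, and suppressing $t$, define
$$c_\alpha=\lambda\,\chi_\alpha(R_j(X))\,b_j(|Z|_\alpha),$$
$$W_j(x)=\sum_\alpha\mathbb E\,c_\alpha\big[K_\alpha(x-X,Z)+K_\alpha(x-Y,-Z)\big].$$
Define $W'_j$ and $\mu_j$ by the same formula, with $K'_\alpha$ and $q_\alpha$ respectively in place of $K_\alpha$. Write $\varphi_j=\phi_{r_{j+3}}$, and set
$$V_j=W_j*\varphi_j,\qquad\bar\mu_j=\mu_j*\varphi_j,\qquad\Sigma_{j+6}=\Sigma_j+\theta\delta^3V_j .$$
The constant $\theta=\theta(d)\in(0,1)$ is chosen below.

Since $\mathbb E\int(|\dot X|+|\dot Y|)\,dt<\infty$, induction shows that $W_j$ and $\Sigma_j$ are absolutely continuous in $t$ with values in every $C^k(\mathbb T^d)$. This justifies the differentiations below for almost every $t$.

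Call $(\omega,\alpha)$ *active* if $R_j(X)\in\operatorname{supp}\chi_\alpha$ and $r_{j+1}\le|Z|_\alpha\le r_{j-1}$. Only active terms contribute to the fields above or to their derivatives. Each $\omega$ has at most $C$ active indices $\alpha$, and has none unless $\mathbf 1_j=1$. Since $e^{1/\delta}$ and $4\delta^{-2}$ are at most $e^L$, active terms satisfy
$$q_\alpha(y,\pm Z)\le Q_\alpha(y):=\gamma_\alpha^{-1}|y|_\alpha^{-d}\,\mathbf 1\{r_{j+2}\le|y|_\alpha\le r_{j-2}\},\qquad\int Q_\alpha\le CL .$$
In particular the kernels have small support, so they make sense on the torus.

By (3.3) and (4.4), $R_j$ oscillates by at most $Ce^{-L}\le\delta$ on balls of radius $10r_{j-2}$. So for an active term,
$$B(X,10r_{j-2})\subset U_\alpha:=\{x:|R_j(x)-R_\alpha|\le3\delta\}.\tag{4.5}$$
The sets $U_\alpha$ have bounded overlap. Hence at most $C$ indices $\alpha$ contribute at a given point $x$. The density bound for $X$ and $Y$ then gives $\mu_j\le CL$. By Lemma 3(c), (3.2) and (4.5),
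$$\|V_j\|_{R_j}+\delta^{-1}|\ell_{R_j}(V_j)|\le C\bar\mu_j\le C\delta^{-2}.\tag{4.6}$$
Lemma 3(c) also gives
$$|\nabla W_j|\le\frac{C\delta^{-2}\mu_j}{r_{j+2}}\le\frac1{2r_{j+3}},\qquad\text{and hence}\qquad|W_j-V_j|\le1 .\tag{4.7}$$
This proves the gradient bound in (4.4) for $\Sigma_{j+6}$.

For small $\theta$, (4.6) allows us to apply Lemma 2 with $W=\theta\delta^3V_j$. It gives
$$|R_{j+6}-R_j|\le C\delta^3\bar\mu_j,\qquad\big||R_{j+6}|^2-|R_j|^2\big|\le C\theta\delta^2 .\tag{4.8}$$
There are at most $\delta^{-2}$ steps. We fix $\theta$ so small that the total change of $|R_j|^2$ is at most $1/4$. This closes the induction, including for the last field constructed.

The sum $\theta\delta^3\sum_jV_j$ telescopes. By (3.1), it is bounded by $C\log(1/\delta)$.

For active terms, Lemma 3(d) bounds $|K'_\alpha(y,\pm Z)|$ by
$$C\delta^{-1}\gamma_\alpha^{-1}|y|_\alpha^{-d}\min(\delta^2,|y|_\alpha/r_{j+1})\,\mathbf 1\{|y|_\alpha\le r_{j-1}\}.$$
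This function has integral at most $C\delta L$. As for $\mu_j$, it follows that $|W_j'|\le C/\delta$. Combining these bounds with (4.7), we obtain the main cancellation:
$$\Big\|\sum_j(W_j+W'_j)\Big\|_{L^\infty}\le C\delta^{-3}\log(1/\delta).\tag{4.9}$$

### 4.3. Variation along the flow

Let $D_t=\partial_t+u\cdot\nabla$, and put
$$g_j=\|D_t\Sigma_j\|_{R_j},\qquad g=\max_jg_j,\qquad h_j=\|D_tW_j\|_{R_j}.$$
We claim that, for almost every $t$,
$$\int g\,dx\le C\delta^{-2}\mathcal D .\tag{4.10}$$
We shall use the following consequence of (3.3) and (4.4):
$$\Big|\frac d{dt}\chi_\alpha(R_j(t,X_t))\Big|\le C\delta^{-1}\big(g(X)+e^N\nu\big).\tag{4.11}$$

**Step 1: bounding $h_j$ by $g$.** Define
$$\mathcal M_\alpha(x)=\int Q_\alpha(y)\frac{|u(x+y)-u(x)|}{|y|_\alpha}\,dy .$$
Since $|y|\le|y|_\alpha$, integration along segments gives
$$\int_{\{x\,:\,B(x,r_{j-2})\subset U_\alpha\}}\mathcal M_\alpha\,dx\le CL\int_{U_\alpha}|Du| .$$
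By (4.5), the density bound and bounded overlap,
$$\sum_\alpha\mathbb E\big[\lambda\mathbf 1_{\rm active}(\mathcal M_\alpha(X)+\mathcal M_\alpha(Y))\big]\le CL\|Du\|_{L^1}.\tag{4.12}$$

For an active term, average the inequality $|u(Y)-u(X)|\le|u(x)-u(X)|+|u(x)-u(Y)|$ over the $|\cdot|_\alpha$-ball of radius $|Z|_\alpha/4$ about the midpoint. This yields
$$|\dot Z|/|Z|_\alpha\le C\big(\mathcal M_\alpha(X)+\mathcal M_\alpha(Y)+e^N\nu\big).\tag{4.13}$$

By Lemma 3(c), (3.2) and (4.5),
$$\big\|D_t[c_\alpha K_\alpha(x-X,Z)]\big\|_{R_j(x)}\le Cq_\alpha(x-X,Z)\Big(|\dot c_\alpha|+\frac{\lambda|u(x)-\dot X|}{\gamma_\alpha|x-X|_\alpha}+\frac{\lambda|\dot Z|}{\gamma_\alpha|Z|_\alpha}\Big).$$
By (4.11),
$$|\dot c_\alpha|\le|\dot\lambda|+C\lambda\delta^{-1}\big(g(X)+e^N\nu\big)+\frac{C\lambda|\dot Z|}{\gamma_\alpha|Z|_\alpha}.$$

Now integrate in $x$, using $|u(x)-\dot X|\le|u(x)-u(X)|+\nu$. For the term containing $|u(x)-u(X)|$, use $q_\alpha\le Q_\alpha$. For all other terms, use $\int q_\alpha\le C\gamma_\alpha/\delta$, (4.13), and $|x-X|_\alpha\ge e^{-N}$. The integral is at most
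$$C\delta^{-1}\big(|\dot\lambda|+\lambda\mathcal M_\alpha(X)+\lambda\mathcal M_\alpha(Y)\big)+C\delta^{-2}\lambda\big(g(X)+e^N\nu\big).$$
The kernel centred at $Y$ obeys the same bound. By (4.12),
$$\int h_j\,dx\le C\delta^{-2}\,\mathbb E[\lambda\mathbf 1_j\,g(X)]+C\delta^{-3}\mathcal D .$$
Summing over $j$, and using (4.3) and the density bound, gives
$$\sum_j\int h_j\,dx\le C\delta^{-2}\int g\,dx+C\delta^{-5}\mathcal D .\tag{4.14}$$

**Step 2: bounding $g$ by the $h_j$.** We have $D_tV_i=(D_tW_i)*\varphi_i+\Gamma_i$, where
$$\Gamma_i(x)=\int\varphi_i(y)\,(u(x)-u(x-y))\cdot\nabla W_i(x-y)\,dy .$$
By (4.7), $\|\Gamma_i\|_{L^1}\le\|Du\|_{L^1}$.

The field $R_i$ oscillates by at most $\delta$ at the scale of $\varphi_i$. So (3.2) gives $\|(D_tW_i)*\varphi_i\|_{R_i}\le2\,h_i*\varphi_i$. To pass from the norm at $R_i$ to the norm at $R_j$, for $j>i$, we use (3.2) and (4.8). Since $D_t\Sigma_j=\theta\delta^3\sum_{i<j}D_tV_i$, this gives
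$$g\le C\delta^3\sum_i\Big[(h_i*\varphi_i)\Big(1+\delta^2\sum_{k\ge i}\bar\mu_k\Big)+|\Gamma_i|\Big].\tag{4.15}$$

The term $k=i$ satisfies $\delta^2\bar\mu_i\le C$. For $k>i$, each $\omega$ contributes to $\bar\mu_k$ a mass of at most $C\delta^{-1}\lambda\mathbf 1_k$. This mass lies within distance $3r_{k-2}\le r_{i+3}$ of $X$. By (4.3),
$$\Big(\varphi_i*\sum_{k>i}\bar\mu_k\Big)(x)\le C\delta^{-1}r_{i+3}^{-d}\,\mathbb E\big[\lambda\mathbf 1\{|X-x|\le2r_{i+3}\}\big]\le C\delta^{-1}.$$
Integrate (4.15), move the convolution onto the second factor, and apply (4.14):
$$\int g\,dx\le C\delta^3\sum_i\int h_i\,dx+C\delta\,\mathcal D\le C\delta\int g\,dx+C\delta^{-2}\mathcal D .$$
The integral of $g$ is finite for almost every $t$, and $\delta$ is small. This proves (4.10).

### 4.4. Conclusion

Consider the modified logarithmic distance
$$\mathcal F=\sum_j\sum_\alpha\chi_\alpha(R_j(X))\,F_j(|Z|_\alpha).$$
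It is absolutely continuous in time, because each $F_j$ is constant near $0$ and on $[r_2,\infty)$. By Lemma 3(a),
$$|F_j(|Z|_\alpha)-F_j(|Z|)|\le\log(1/\delta)\,\mathbf 1_j .\tag{4.16}$$

There are two kinds of terms in $\mathbb E[\lambda\dot{\mathcal F}]$.

First, the derivative may fall on $\chi_\alpha$. Since $\sum_\alpha\chi_\alpha=1$ on $\mathcal S$, we may subtract $F_j(|Z|)$ from $F_j(|Z|_\alpha)$. By (4.16), (4.11) and (4.3), these terms total at most
$$C\delta^{-1}\log(1/\delta)\Big(\int g\,dx+\mathcal D\Big).$$

Second, the derivative may fall on $F_j$. By Lemma 3(b) and hypothesis (ii), these terms total
$$\int\sum_j(W_j+W_j'):Du\,dx+O\big(\delta^{-3}e^N\mathbb E[\lambda\nu]\big).$$

Thus (4.9) and (4.10) give
$$|\mathbb E[\lambda\dot{\mathcal F}]|\le C\delta^{-3}\log(1/\delta)\,\mathcal D .$$
By (4.2), (4.3) and (4.16), the sum of the functions $\mathcal F$ over the six residue classes differs from $\Lambda(|Z|)$ by at most $CL$. Integration by parts in time now proves (4.1), and with it Proposition 1. ∎

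## 5. Fields of bounded deformation

In this section $\operatorname{div}u=0$ and $M=M_{BD}<\infty$. The norm $\|\cdot\|_1$ is that of $L^1((0,T)\times\mathbb T^d)$.

### 5.1. Korn's inequality on one range of scales

The next lemma combines two known ideas. One is the pigeonhole principle for norms of mollified gradients, as in [19]. The other is the rigidity of fields whose symmetric gradient has a fixed direction; compare [15].

**Lemma 4.** *Let $0<h\le1/4$ and $n=\lceil h^{-2}\rceil$. There are a radius $r\in[ch^n,h]$ and a divergence-free field $w\in L^1_tC^2_x$ such that*
$$\|u-w\|_1\le ChrM,\qquad\|Ew\|_1\le M,\qquad\sup_{|z|\le r}\|Dw(t,x+z)-Dw(t,x)\|_1\le CM .$$

The constants do not depend on $h$.

*Proof.* **Step 1: a local inequality.** Let $\sigma$ be symmetric and traceless, with $|\sigma|=1$. We claim that, for every smooth vector field $w$, smooth function $\mu$, and $|z|\le r$,
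$$\int_{B_r}|Dw(y+z)-Dw(y)|\,dy\le C\int_{B_{C_0r}}\big(|Ew|+|\mu|+r|\nabla(Ew-\sigma\mu)|\big),\tag{5.1}$$
where $C$ and $C_0\ge2$ depend only on $d$.

Take a plane on which the quadratic form $\sigma$ has both signs. It has a basis of unit vectors $\xi,\zeta$ with
$$\xi\cdot\sigma\xi=\zeta\cdot\sigma\zeta=0,\qquad\beta:=\xi\cdot\sigma\zeta\ne0 .$$
Let $\varpi=\frac12(\xi\cdot\partial_\zeta w-\zeta\cdot\partial_\xi w)$ be the corresponding component of the skew part of $Dw$. For every vector $p$,
$$\partial_p\varpi=\partial_\zeta(\xi\cdot Ew\,p)-\partial_\xi(\zeta\cdot Ew\,p).$$
Write $H=|\nabla(Ew-\sigma\mu)|$. It follows that
$$|\partial_\xi(\varpi+\beta\mu)|+|\partial_\zeta(\varpi-\beta\mu)|\le CH,\qquad|\partial_p\varpi|\le C|p|H\quad\text{if }p\perp\sigma\xi,\ \sigma\zeta .$$
Every $z$ can be written as $s\xi+s'\zeta+p$ with such a $p$, by taking $s=z\cdot\sigma\zeta/\beta$ and $s'=z\cdot\sigma\xi/\beta$. Integrate along these three segments, and then over $y\in B_r$. This proves (5.1) with $\varpi$ in place of $Dw$, with constants depending on $\beta$.

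Since $\sigma$ is traceless and nonzero, the admissible planes form a nonempty open set. A skew form vanishing on all of them is zero, so finitely many of them determine the skew part of $Dw$. The same planes work, with uniform constants, for all nearby $\sigma$. Compactness of the set of $\sigma$ makes the constants depend only on $d$. The symmetric part of $Dw$ is bounded by the term $|Ew|$. This proves (5.1).

**Step 2: mollification.** For smooth divergence-free $v$,
$$\partial_s(v*\phi_s)(x)=\int Dv(x+sy)\,y\,\phi(y)\,dy=2\int Ev(x+sy)\,y\,\phi(y)\,dy .$$
Indeed, $y\phi(y)$ is the gradient of a compactly supported function, so $\int v(x+sy)\cdot y\,\phi(y)\,dy=0$. Differentiating this in $x$ shows that $Dv^{\mathsf T}$ contributes nothing. By approximation, every divergence-free $v$ of bounded deformation satisfies
$$\|v-v*\phi_s\|_{L^1(\mathbb T^d)}\le Cs\,|Ev|(\mathbb T^d).\tag{5.2}$$

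**Step 3: choice of scale.** Set $v_{n+1}=u*\phi_{h^{n+1}}$, and $v_k=v_{k+1}*\phi_{h^k}$ for $k=n,\dots,1$. The numbers $\|Ev_k\|_1$ are nondecreasing in $k$ and at most $M$. Choose $k\le n$ with
$$\|Ev_{k+1}\|_1-\|Ev_k\|_1\le M/n .$$
Write $P=Ev_{k+1}$ and $\sigma(t,x)=Ev_k/|Ev_k|$. Where $Ev_k=0$, let $\sigma$ be a fixed symmetric traceless unit matrix. Then
$$\iiint\phi_{h^k}(x-y)\,\big(|P(y)|-\sigma(x):P(y)\big)\,dy\,dx\,dt\le M/n .$$
Since $\big|P-\sigma|P|\big|^2=2|P|\,(|P|-\sigma:P)$, the Cauchy–Schwarz inequality gives
$$\iiint\phi_{h^k}(x-y)\,\big|P(y)-\sigma(x)|P(y)|\big|\,dy\,dx\,dt\le\sqrt2\,hM .\tag{5.3}$$

Take
$$r=\frac{h^k}{4C_0},\qquad w=v_{k+1}*\phi_{h^{k+1}},\qquad\mu=|P|*\phi_{h^{k+1}} .$$
Then $\|Ew\|_1\le M$ and $\|\mu\|_1\le M$. Summing (5.2) gives $\|u-w\|_1\le ChrM$.

Apply (5.1) on the ball centred at $x$, with the constant matrix $\sigma(t,x)$. Its last term is at most
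$$Ch^{-1}\int_{B(x,h^k/2)}\big|P(y)-\sigma(x)|P(y)|\big|\,dy .$$
Divide by $r^d$, integrate in $(t,x)$, and use (5.3). This proves the last assertion. ∎

### 5.2. Proof of Theorem C(b)

We may assume that $N$ is large. Apply Lemma 4 with $h=e^{-N}$. Then $\eta\le\exp(-e^{3N})\le hr$. Regard $X$ and $Y$ as approximate trajectories of $w$. The error $\nu=|\dot X-w(X)|+|\dot Y-w(Y)|$ satisfies
$$\mathbb E\int_0^T\nu\,dt\le Chr(1+M).\tag{5.4}$$

Let $S$ be the skew part of $Dw$, and put
$$f(t,x,y)=w(t,x+y)-w(t,x)-S(t,x)y .$$
Then $D_yf=Dw(x+y)-Dw(x)+Ew(x)$ and $f(t,x,0)=0$. So Lemma 4 gives
$$\|D_yf(\cdot,\cdot,y)\|_1+r^{-1}\|f(\cdot,\cdot,y)\|_1\le CM\qquad(|y|\le r).\tag{5.5}$$
Let $\Psi_t(p)$ be the flow of $w$, which preserves measure. Define rotations $O_t(p)$ by $\dot O=S(t,\Psi_t(p))\,O$ and $O_0=I$.

**Cutting time.** Put
$$J(t,x)=r^{-d-1}\int_{B_r}|f(t,x-y,y)|\,dy .$$
By (5.5), $\|J\|_1\le CM$. Let $\tau$ be the first time at which $|X-Y|\ge r/20$, or $T$ if there is none.

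Fix a small constant $c_0$. Cut $[0,\tau]$ each time the integral of $J(t,X_t)+\nu_t/r$ has increased by $c_0$. If $\tau=0$, use no intervals. By (5.4) and the density bound,
$$\mathbb E[\text{number of intervals}]\le C(1+M).\tag{5.6}$$

Say that $p\in\mathbb T^d$ *accompanies* an interval $I=[t_0,t_1]$ if $|X_t-\Psi_t(p)|\le r/20$ throughout $I$. We claim that
$$cr^d\le|\{p:\ p\text{ accompanies }I\}|\le Cr^d .\tag{5.7}$$
The upper bound holds because $\Psi_{t_0}$ preserves measure.

For the lower bound, consider the points $p$ with $|X_{t_0}-\Psi_{t_0}(p)|\le r/40$. Let $y=X_t-\Psi_t(p)$. Since $S$ is skew, $\frac d{dt}|y|\le|f(t,X_t-y,y)|+\nu$ while $|y|\le r/20$. If such a $p$ fails to accompany $I$, then
$$\frac r{40}\le\int_I\big(|f(t,X_t-y,y)|+\nu\big)\mathbf 1\{|y|\le r/20\}\,dt .$$
The integral of the right side over all $p$ is at most $Cc_0r^{d+1}$. So the failing points have measure at most $Cc_0r^d$. For small $c_0$ this is less than $\frac12|B_{r/40}|$, which proves (5.7).

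**Applying Proposition 1.** Fix $p$. Let $\Omega_p$ be the set of pairs $(\omega,I)$ such that $p$ accompanies $I$. Give it the measure $\mathbb P_p=r^{-d}\,\mathbb P\otimes(\text{counting measure})$. On $I$, define
$$\tilde X=r^{-1}O^{\mathsf T}(X-\Psi(p)),\qquad\tilde Y=r^{-1}O^{\mathsf T}(Y-\Psi(p)).$$
These curves stay in $\overline B_{1/10}$, which we regard as a subset of $\mathbb T^d$. The intervals belonging to one $\omega$ have disjoint interiors, so hypothesis (i) holds.

Let $\psi$ be a cutoff equal to $1$ on $B_{1/4}$ and supported in $B_{1/3}$. The field
$$u_p(t,y)=\psi(y)\,r^{-1}O^{\mathsf T}f(t,\Psi_t(p),rOy)$$
is divergence-free on $B_{1/4}$, so hypothesis (ii) holds. Direct differentiation shows that
$$|\dot{\tilde X}-u_p(\tilde X)|+|\dot{\tilde Y}-u_p(\tilde Y)|=\nu/r .$$

Apply Proposition 1 for almost every $p$, and integrate in $p$. Each of the three terms on the right is controlled:

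- By (5.5) and measure preservation, $\int M_{BV}(u_p)\,dp\le CM$.
- By (5.6) and (5.7), $\int\mathbb P_p(\Omega_p)\,dp\le C(1+M)$.
- By (5.4) and (5.7), the error term contributes at most $Ce^Nr^{-1}\mathbb E\int\nu\,dt\le C(1+M)$.

On the left, use the lower bound in (5.7) and sum the increments over consecutive intervals. Since $\mathbb E\Lambda(|X_0-Y_0|/r)\le\eta/(hr)\le1$, we obtain
$$\mathbb E\,\Lambda(|X_\tau-Y_\tau|/r)\le C(1+M)N^{3/4}\log N .$$
On the set where $\sup_t|X_t-Y_t|\ge r/20$, the integrand is at least $N-\log20$. This set therefore has measure at most $C(1+M)N^{-1/4}\log N$. Outside it, $\sup_t|X_t-Y_t|\le e^{-N}$. ∎

## 6. Proofs of Theorems B and A

*Proof of Theorem B.* The flows $\Phi^s$ of $u*\phi_s$ preserve measure. As approximate trajectories of $u$, they have error $\|u-u*\phi_s\|_{L^1}\to0$. By Theorem C(b), they are Cauchy in $L^1(\mathbb T^d;C([0,T];\mathbb T^d))$. Their limit $\Phi$ preserves measure.

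Approximating $u$ in $L^1$ by continuous fields shows that $(u*\phi_s)(t,\Phi^s_t)\to u(t,\Phi_t)$ in $L^1$. Hence $\Phi$ is a regular Lagrangian flow. Uniqueness follows from Theorem C(b) with $\eta=0$, with $\mathbb P$ a small multiple of Lebesgue measure, and $N\to\infty$.

Fix $t$, and let $\Theta$ be the flow of $-u(t-s,\cdot)$. Apply Theorem C(b) to the curves $s\mapsto\Phi_{t-s}(x)$ and $s\mapsto\Theta_s(\Phi_t(x))$. It gives $\Theta_t\circ\Phi_t=\mathrm{id}$ almost everywhere. Since $\Phi_t$ preserves measure, it is invertible almost everywhere, and $\rho_0\circ\Phi_t^{-1}$ is a weak solution.

Conversely, let $\rho$ be a bounded weak solution, taken weakly continuous in time. Constants are solutions, so we may assume $0\le\rho\le1$. We use Ambrosio's superposition principle [3]: a nonnegative weakly continuous solution with $\rho u\in L^1$ is the family of time marginals of a finite measure $\mathbb P$ on integral curves $X$ of $u$.

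Put $Y_t=\Phi_t(X_0)$. Theorem C(b) applies with $\eta=0$, so $X=Y$ almost everywhere. Hence $\rho_t=\rho_0\circ\Phi_t^{-1}$. ∎

*Proof of Theorem A.* We apply Theorem C(a) backwards in time. In both parts we use that $N^{1/4}\le B\log N$, with $N,B\ge2$, implies $N\le CB^4\log^4B$.

Suppose the flow mixes $A$ to scale $\varepsilon=e^{-N}$. We may assume $N\ge2$. Choose $x$ uniformly in $\mathbb T^d$ and $y$ uniformly in $B(x,\varepsilon)$, and follow both backwards from time $T$. Both curves have uniform marginals, and $\eta\le\varepsilon$.

With probability $1/4$, the point $\Phi_T^{-1}(x)$ lies in $\{1/8\le x_d\le3/8\}$. Given $x$, the point $\Phi_T^{-1}(y)$ lies outside $A$ with probability at least $\kappa$. When both events occur, the two points are at distance at least $1/8$. Therefore
$$\kappa/32\le C(1+M)N^{-1/4}\log N ,$$
which proves the first assertion.

For the second we use optimal transport, as in [22]. By Kantorovich–Rubinstein duality, there is a coupling $\mathbb P$ of $\rho_T^+\,dx$ and $\rho_T^-\,dx$ with $\mathbb E|x-y|=\|\rho_T\|_{\dot W^{-1,1}}=:e^{-N}$. Again we may assume $N\ge2$. Transport this coupling backwards. Its marginals stay below Lebesgue measure, and at time $0$ it couples $\rho_0^+\,dx$ and $\rho_0^-\,dx$. Hence
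$$\|\rho_0\|_{\dot W^{-1,1}}\le C(1+M)N^{-1/4}\log N ,$$
which proves the second assertion. ∎
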